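# The Torelli theorem for open Riemann surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the periods of square-integrable differentials determine every parabolic Riemann surface up to polar sets, and every maximal Riemann surface up to conformal equivalence. No assumption is made on the size or position of the handles. We also prove that a disc with infinitely many holes is determined, up to conformal or anticonformal equivalence, by the Gram matrix of its period functionals.

## 1. Introduction

Let $X$ be a connected Riemann surface. For $\gamma\in H_1(X,\mathbb Z)$, let $\|\gamma\|$ be the norm of the period functional $\alpha\mapsto\int_\gamma\alpha$ on closed real $L^2$ forms. By Accola [A1], $\|\gamma\|^2$ is the extremal length of the class $\gamma$. The **period lattice** $\Lambda(X)$ is $H_1(X,\mathbb Z)$ modulo the classes of norm zero. It need not be discrete. An **isomorphism** of period lattices is a group isomorphism preserving norms and intersection numbers.

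Dubashinskiy [D] determined when the loops around the holes of an infinitely connected planar domain form a Riesz basis for this norm. He also proposed studying the integer classes in $L^2$ homology as an intrinsic invariant of Riemann surfaces. We address the basic question about this invariant: does it determine the surface?

**Previous results.** For closed surfaces the answer is Torelli's theorem. The theory of $L^2$ differentials on open surfaces goes back to Nevanlinna [N] and Ahlfors [Ah]; see [A2] for the programme of extending the classical theorems. McKean and Trubowitz [MT] constructed theta functions for the hyperelliptic surfaces of Hill's equation. The strongest Torelli theorem in infinite genus that I know is due to Feldman, Knörrer and Trubowitz [FKT, Theorem 13.1]. It concerns parabolic surfaces assembled from a compact piece, finitely many plane domains and a sequence of handles, subject to six geometric hypotheses that restrict the size and distribution of the handles.

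**New results.** The first theorem applies to all surfaces of infinite genus.

**Theorem 1.** *Let $X,Y$ have infinite genus and let $\Phi:\Lambda(X)\to\Lambda(Y)$ be an isomorphism. Then $X$ and $Y$ embed conformally in one Riemann surface $Z=X\cup Y$ so that, with a fixed sign,*
$$\gamma\cdot_Z\delta=\pm\,(\Phi\gamma)\cdot_Y\delta$$
*for all cycles $\gamma$ in $X$ and $\delta$ in $Y$.*

A surface is *parabolic* if it has no Green function. It is *maximal* if it is not a proper subdomain of another Riemann surface. The maximal surfaces of finite genus are the closed ones, and every surface lies in a maximal one [B].

**Theorem 2 (Torelli theorem).** *Let $\Phi:\Lambda(X)\to\Lambda(Y)$ be an isomorphism.*

*(a) If $X,Y$ are parabolic, there are closed polar sets $F\subset X$, $F'\subset Y$ and a biholomorphism $X\setminus F\to Y\setminus F'$ inducing $\Phi$ or $-\Phi$.*

*(b) If $X,Y$ are maximal, there is a biholomorphism $X\to Y$ inducing $\Phi$ or $-\Phi$ modulo the radical of the intersection form.*

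Part (a) is sharp, since removing a closed polar set does not change $\Lambda$.

For the domains of [D] we need neither hypothesis. These are the domains $\Omega=\mathbb D\setminus\bigcup_{j\ge1}B_j$, where the holes $B_j$ are disjoint nondegenerate continua that do not separate the plane and accumulate only at $\partial\mathbb D$. Let $u_j$ be the harmonic measure of $B_j$. The Gram matrix of the period functionals is $\big(\int_\Omega\nabla u_j\cdot\nabla u_k\big)_{j,k}$.

**Theorem 3.** *If two such domains $\Omega,\Omega'$ have the same Gram matrix, there is a conformal or anticonformal homeomorphism $f:\Omega\to\Omega'$ with $u_j'\circ f=u_j$ for all $j$.*

I do not know whether the conclusion of Theorem 2(a) holds for all surfaces of infinite genus.

**Method.** The theta series of $\Lambda$ generally diverges, but it is the Fourier series of a positive measure. The Radon–Nikodym derivatives of the translates of this measure form an entire function that satisfies Fay's identity for both surfaces (§2). At a double zero of this function, the two identities produce a correspondence between the surfaces, which is nonempty for topological reasons (§§3–4). We then show that it is the graph of a conformal map (§5).

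The use of double points goes back to Andreotti and Mayer [AM], and their determinantal description to Kempf [K]. The Heisenberg-group view of theta functions is classical [M].

## 2. The theta function of a period lattice

### 2.1. The Abel map

Write $\langle\alpha,\beta\rangle=\int\alpha\wedge*\beta$. For a cycle $\gamma$, choose a closed compactly supported form $\eta_\gamma$ with $\int_\gamma\alpha=\int\eta_\gamma\wedge\alpha$ for closed $\alpha$. Let $\Pi$ be the orthogonal projection onto the closure of $dC_c^\infty(X)$, and put $\sigma_\gamma=(1-\Pi)\eta_\gamma$. This form is harmonic, $*\sigma_\gamma$ reproduces the period along $\gamma$, and
$$\|\sigma_\gamma\|=\|\gamma\|,\qquad \int_\delta\sigma_\gamma=\int\sigma_\delta\wedge\sigma_\gamma=\delta\cdot\gamma .$$

Identify $\gamma\in\Lambda$ with $\sigma_\gamma$. Let $H$ be the closed real span of $\Lambda$, and extend $\langle\ ,\ \rangle$ bilinearly to $V=H\oplus iH$. Define a holomorphic $V$-valued form $\omega$ by $\langle\omega,h\rangle=\frac12(h+i*h)$ for $h\in H$. Its period $\lambda_\delta$ along $\delta$ satisfies
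$$\langle\lambda_\delta,\gamma\rangle=\tfrac12\big(\delta\cdot\gamma+i\langle\delta,\gamma\rangle\big).$$

The values of $\omega$ and the vectors $\lambda_\delta$ have the same closed complex span. Indeed, if $\langle\omega,v\rangle$ has no periods, it is orthogonal to every $*\sigma_\delta$. Being an eigenform of $*$, it is also orthogonal to every $\sigma_\delta$. It lies in the closed span of these forms, so it vanishes.

We treat two settings together.

**(I)** $X$ has infinite genus, and $C=X$. The *data* are the period lattice.

**(II)** $X=\Omega$ is as in Theorem 3, and the *data* are its Gram matrix. Attach a border circle at each hole, and let $C$ be the double of $\Omega$ along these circles. It has infinite genus.

In (II), the loop $\gamma_j$ around $B_j$ has $\sigma_{\gamma_j}=-du_j$. These forms extend to $C$ by odd reflection, so $\omega$ extends to $C$. The space $H$ is isometric to the closed span of the $u_j$ in $W_0^{1,2}(\mathbb D)$. The value on $B_j$ is a bounded functional on this span, so there are $c_j\in H$ with $\langle c_j,\gamma_k\rangle=\delta_{jk}$. The $c_j$ span a dense subspace: an element annihilated by all of them is a harmonic function in $W_0^{1,2}(\Omega)$, hence zero. The periods of $\omega$ on $C$ are generated by the $\lambda_{\gamma_j}$ and the differences $c_j-c_k$, which come from doubled arcs joining two holes.

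Thus, in both settings, the space $V$, the group $\mathcal L$ of periods of $\omega$ on $C$, and the closed span of the values of $\omega$ depend only on the data. On the universal cover $\mathbb D$ of $C$, define the Abel map $a_p=\int_0^p\omega$. Write $\dot a_p$ for its derivative, and $a_{\mathbf p}=\sum a_{p_i}$ for a tuple $\mathbf p$.

### 2.2. Fay curves

Let $\theta\not\equiv0$ be an entire function on a Banach space $V_0$. Let $\mathcal L\subset V_0$ be a subgroup such that $\theta(z+\lambda)/\theta(z)$ is entire and zero-free for each $\lambda\in\mathcal L$. A **Fay curve** is a Riemann surface $C$ with universal cover $\mathbb D$, together with holomorphic maps $a:\mathbb D\to V_0$ and $E:\mathbb D^2\to\mathbb C$, satisfying the following.

1. The form $da$ descends to $C$, its group of periods is $\mathcal L$, and the $\dot a_p$ span a dense subspace.
2. The function $E$ is antisymmetric, and $E(p,q)/(p-q)\to1$ at the diagonal. It vanishes, to first order, exactly when $p,q$ have the same image in $C$.
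3. The functions
$$F_k(z;\mathbf p,\mathbf q)=\theta(z+a_{\mathbf p}-a_{\mathbf q})\,\frac{\prod_{i<j}E(p_i,p_j)E(q_j,q_i)}{\prod_{i,j}E(p_i,q_j)},\qquad \mathbf p,\mathbf q\in\mathbb D^k,$$
satisfy
$$\theta(z)^{k-1}F_k(z;\mathbf p,\mathbf q)=\det\big(F_1(z;p_i,q_j)\big).\tag{1}$$

For the Riemann theta function and prime form of a closed surface, (1) is Fay's identity [F, Corollary 2.19]. If $(C,a,E)$ is a Fay curve, so is $(C,-a,E)$.

**Proposition 4.** *Suppose two surfaces have the same data. There are a Banach space $V_0\subset V$ and an entire function $\theta$ on $V_0$ for which both associated surfaces $C$, with their Abel maps, are Fay curves. The function $\theta$ has a zero of multiplicity at least three, and*
$$\theta(z+\lambda_\delta)=\mathrm{const}_\delta\, e^{-2\pi i\langle z,\delta\rangle}\theta(z).\tag{2}$$
*In (II), the $c_j$ span a dense subspace of $V_0$, and $\theta(z+c_j)=\theta(z)$.*

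**Proof. Step 1: the theta measure.** Choose $\varepsilon:\Lambda\to\{\pm1\}$ with $\varepsilon(\gamma+\delta)=\varepsilon(\gamma)\varepsilon(\delta)(-1)^{\gamma\cdot\delta}$, using a basis of $\Lambda/2\Lambda$. Let $T$ be the compact character group of the abstract group $\Lambda$. We claim that for each $z\in V$ there is a complex measure $m_z$ on $T$ with
$$\int\overline{\chi(\gamma)}\,dm_z(\chi)=\varepsilon(\gamma)e^{-\frac\pi2\|\gamma\|^2+2\pi i\langle z,\gamma\rangle},\qquad \|m_z\|\le e^{2\pi\|\operatorname{Im}z\|^2}.\tag{3}$$

The real $L^2$ forms on $X$ form a complex Hilbert space under $*$. Its bosonic Fock space has a vacuum $\mathbf 1$ and unitary Weyl operators, which we normalize by
$$W(\alpha)W(\beta)=e^{\pi i\int\alpha\wedge\beta}W(\alpha+\beta),\qquad (W(\alpha)\mathbf 1,\mathbf 1)=e^{-\pi\|\alpha\|^2/2}.$$
Then $U_\gamma=\varepsilon(\gamma)W(\sigma_\gamma)$ is a unitary representation of $\Lambda$. For $z=x+iy$, the matrix coefficient
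$$\big(U_\gamma W(*x+y)\mathbf 1,\ W(*x-y)\mathbf 1\big)$$
equals the Fourier coefficient in (3) times a constant of modulus $e^{-2\pi\|y\|^2}$. The spectral theorem proves the claim, and shows that $\mu=m_0$ is a probability measure.

The map $z\mapsto m_z$ is holomorphic, since it is locally bounded and its Fourier coefficients are holomorphic. Let $\theta(z)\in L^1(\mu)$ be the density of the absolutely continuous part of $m_z$. This is an $L^1(\mu)$-valued entire function with $\theta(0)=1$, and **it depends only on $\Lambda$ and $\varepsilon$**. Comparing Fourier coefficients gives
$$m_{z+\lambda_\delta}=\varepsilon(\delta)\overline{\chi(\delta)}\,e^{\frac\pi2\|\delta\|^2-2\pi i\langle z,\delta\rangle}m_z,$$
and $m_{z+c_j}=m_z$ in (II). So each required transformation law holds almost surely.

**Step 2: approximation by closed surfaces.** Exhaust $X$ by interiors $X_n$ of compact bordered surfaces. In (I), use relatively compact domains with analytic boundary. In (II), intersect $\Omega$ with Jordan domains that exhaust $\mathbb D$ and are bounded by analytic curves in $\Omega$. Each compact subset of $C$ lies in the Schottky double $\hat X_n$ for large $n$.

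Give the index $n$ to the objects of §2.1 formed on $X_n$. Extending forms by zero, we have $\Pi_n\uparrow\Pi$ and
$$\sigma_\gamma^n-\sigma_\gamma=(\Pi-\Pi_n)\eta_\gamma=(\Pi-\Pi_n)\sigma^n_\gamma.\tag{4}$$
Hence $\|\gamma\|_n\downarrow\|\gamma\|$. Regard $V_n$ as $\operatorname{Hom}(H_1(X_n),\mathbb C)$ with the dual norm. Restriction $V\to V_n$ is a contraction. Say that $z^n\in V_n$ *approximates* $z\in V$ if $\|z^n-z\|_n\to0$.

By the mean value property, and reflection in (II), integration of our harmonic forms along a fixed path in $C$ is the scalar product with a fixed $L^2$ form. So (4) shows that $a^n_p$ approximates $a_p$.

The Riemann theta function of $\hat X_n$, in a suitable canonical basis, is
$$\theta_n(z)=\sum_{\gamma\in H_1(X_n)}\varepsilon(\gamma)e^{-\frac\pi2\|\gamma\|_n^2+2\pi iz(\gamma)}.$$
To see this, take a basis $\gamma_j$ of $H_1(X_n)$, and let $A_j$ be the doubles of the dual relative cycles. The $\sigma^n_{\gamma_j}$ extend oddly to $\hat X_n$, so the forms $\phi_j=\frac12(\sigma^n_{\gamma_j}+i*\sigma^n_{\gamma_j})$ are $A$-normalized. As conjugate cycles take $\gamma_j+\sum_k n_{jk}A_k$, with integers satisfying $n_{kj}-n_{jk}=\gamma_j\cdot\gamma_k$ and $(-1)^{n_{jj}}=\varepsilon(\gamma_j)$. The period matrix is then $\tau_{jk}=\frac12(n_{jk}+n_{kj}+i\langle\gamma_j,\gamma_k\rangle_n)$, which gives the stated series.

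**Step 3: convergence.** Let $\chi$ have law $\mu$. Let $g_n$ be an independent Gaussian vector in $\operatorname{Hom}(H_1(X_n),\mathbb R)$ with
$$\mathbb E\,e^{2\pi ig_n(\gamma)}=e^{-\frac\pi2(\|\gamma\|_n^2-\|\gamma\|^2)}.$$
Define $e_n\in\operatorname{Hom}(H_1(X_n),\mathbb R/\mathbb Z)$ by $e^{2\pi ie_n(\gamma)}=\chi(\gamma)e^{2\pi ig_n(\gamma)}$. If $\mu$ is replaced by $m_z$, the resulting distribution of $e_n$ is $\theta_n(e+z)\,de$, as Fourier coefficients show. Put
$$\vartheta_n(z)=\theta_n(e_n+z)/\theta_n(e_n).$$
Applying (3) to $X_n$ gives $\mathbb E|\vartheta_n(z)|\le e^{2\pi\|z\|_n^2}$ on $V_n$.

We claim that $\vartheta_n(z^n)\to\theta(z)$ in probability whenever $z^n$ approximates $z$. By the last bound and Cauchy's estimate, we may take $z^n=z$. Temporarily give $\chi$ the law $\nu$ proportional to $\mu+|m_z|$, and let $\mathbb E_n$ be conditional expectation given $e_n$. Since $g_n(\gamma)\to0$ in probability, $\mathbb E_nf\to f$ in $L^1$ when $f(\chi)=\chi(\gamma)$. By density the same holds for all $f\in L^1(\nu)$. The claim follows from
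$$\vartheta_n(z)=\frac{\mathbb E_n(dm_z/d\nu)}{\mathbb E_n(d\mu/d\nu)}.$$

The $L^1$ bound now gives $\mathbb E|\vartheta_n(z^n)-\theta(z)|^{1/2}\to0$. Apply this to linear combinations of finitely many vectors $z_j$ with approximants $z_j^n$. Integrate over the coefficients and use the submean inequality. Along a subsequence we obtain
$$\vartheta_n\Big(\sum\zeta_jz_j^n\Big)\longrightarrow\theta\Big(\sum\zeta_jz_j\Big)\quad\text{almost surely, locally uniformly in }\zeta.\tag{5}$$
One subsequence serves countably many such families.

The prime forms $E^n$ of $\hat X_n$, pulled back to larger and larger subdiscs of $\mathbb D$, also converge along a subsequence. Indeed, $\beta_n=\partial_p\partial_q\log E^n$ is the sum of Schiffer's kernel and $\pi\sum(\operatorname{Im}\tau)^{-1}_{jk}\phi_j(p)\phi_k(q)$. Both terms define operators on $L^2$ forms with norm bounded by an absolute constant [SS], [F]. By the mean value property, the holomorphic differences $\beta_n-\beta_m$ are locally uniformly bounded. Now apply Montel's theorem to
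$$E^n/E^m=\exp\Big(-\tfrac12\int_q^p\!\!\int_q^p(\beta_n-\beta_m)\Big).$$
The limit $E$ has property 2.

**Step 4: the Banach space.** Given $v_j\in V$ with $\sum\|v_j\|<\infty$, let $V_0$ be the image of $\ell^1$ under $\zeta\mapsto\sum\zeta_jv_j$, with the quotient norm. By (3), the $k$-linear Taylor coefficients $T_k$ of $\theta:V\to L^1(\mu)$ satisfy $\|T_k\|^{1/k}\to0$. Hence
$$\mathbb E\sum_kR^k\sum_{j_1,\dots,j_k}|T_k(v_{j_1},\dots,v_{j_k})|<\infty\qquad\text{for every }R.$$
So almost every sample of $\theta$ is entire on $\ell^1$. It descends to $V_0$, because the kernel is separable.

We choose the generators $v_j$ as follows. If $\sum a^{(k)}p^k$ is either Abel map, include small multiples of the summable sequences $\big((1-1/m)^ka^{(k)}\big)_k$ for $m\ge2$. Both Abel maps are then holomorphic into $V_0$. In (II), also include small multiples of the $c_j$.

Let $\mathcal D$ be the span of the derivatives of one Abel map, or the span of the $c_j$. These spaces have the same closure in $V$. For each generator $v$ and each $\mathcal D$, choose $d_k\in\mathcal D$ converging rapidly to $v$ in $V$, and add the generators $2^k(v-d_k)$. Then $d_k\to v$ in $V_0$. Repeat this for the new generators, countably many times, keeping the sum of the norms finite. Each $\mathcal D$ is now dense in $V_0$.

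By (5), Fay's identity passes to the limit on a countable dense set of arguments, and hence everywhere. Steps 2 and 3 apply to each surface with the same $\theta$. So almost every sample makes both surfaces Fay curves.

**Step 5: a triple zero.** By Riemann's singularity theorem, the zeros of $\theta_n$ of multiplicity at least three form a translate of the Brill–Noether locus $W^2_{g-1}$. This is a degeneracy locus whose Porteous class is a positive multiple of the ninth power of the principal polarization [ACGH, Chapters VI–VII]. That class therefore vanishes on the complement of the locus.

Choose nine disjoint handles in $C$, and let $\lambda_1^n,\dots,\lambda_{18}^n$ be the periods of their standard cycles. Under the map
$$\mathbb R^{18}/\mathbb Z^{18}\to\operatorname{Jac}(\hat X_n),\qquad \zeta\mapsto e_n+\sum\zeta_j\lambda^n_j,$$
the polarization pulls back to a symplectic class. So this torus meets the locus. By compactness and (5), $\theta$ has a zero at which all derivatives of order at most two in the directions $v_j$ vanish. Its multiplicity is at least three.

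Fix a sample of $\theta$ with all these properties. ∎

## 3. Zeros of $\theta$

Sections 3–5 use only the definition of a Fay curve and the existence of a zero of multiplicity at least three. Let $\Theta$ be the zero set of $\theta$, and let $\Theta_r$ be the set of zeros of multiplicity at least $r$. A *double point* is a zero of multiplicity exactly two. "Generic" means outside a proper analytic subset. For $\alpha,\beta\in\mathbb C^2$, put $[\alpha,\beta]=\det(\alpha,\beta)$.

**Lemma 5.** *Let $(C,a,E)$ be a Fay curve and $e$ a zero of multiplicity $r$. Then $r$ is the least $k$ with $F_k(e;\cdot,\cdot)\not\equiv0$. There are holomorphic maps $s,s^*:\mathbb D\to\mathbb C^r$, each with linearly independent components, and a holomorphic $r\times r$ matrix $N$ near $e$, with $N(e)=0$, such that $M=dN_e$ satisfies*
$$\theta=\det N,\qquad M\dot a_p=s(p)s^*(p)^T,\qquad F_r(e;\mathbf p,\mathbf q)=\det(s(p_i))\det(s^*(q_i)).\tag{6}$$
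*Near $e$ we have $\Theta_r=\{N=0\}$, and $s,s^*,M$ may be chosen continuously along this set. If $r=2$, then*
$$d\theta_{e+a_p-a_q}=E(p,q)\,l(s(p),s^*(q)),\qquad l(\alpha,\beta)(v):=\beta^T\operatorname{adj}(Mv)\,\alpha.\tag{7}$$

Note that $l(\alpha,\beta)(\dot a_p)=[s(p),\alpha]\,[s^*(p),\beta]$.

**Proof.** If $F_k(e;\cdot,\cdot)\equiv0$, differentiating at $\mathbf p=\mathbf q$ gives $d^k\theta_e(\dot a_{p_1},\dots,\dot a_{p_k})=0$. By density this cannot hold for all $k$. Provisionally, let $r$ be the least $k$ with $F_k(e;\cdot,\cdot)\not\equiv0$.

Choose generic $r$-tuples $\mathbf p^0,\mathbf q^0$. For $z$ near $e$, the point $z_0=z+a_{\mathbf p^0}-a_{\mathbf q^0}$ is not in $\Theta$. Put
$$S(p,q)=F_1(z_0;p,q)/\theta(z_0),\qquad g(p)=\prod_jE(p,p^0_j)/E(p,q^0_j).$$
Identity (1) at $z_0$, for the tuples $(\mathbf p,\mathbf q^0)$ and $(\mathbf q,\mathbf p^0)$, gives
$$F_k(z;\mathbf p,\mathbf q)=c(z)\prod_i\frac{g(p_i)}{g(q_i)}\,
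\det\begin{pmatrix}S(p_i,q_j)&S(p_i,p^0_j)\\ S(q^0_i,q_j)&S(q^0_i,p^0_j)\end{pmatrix},\tag{8}$$
where $c$ is zero-free and independent of $k$.

Set $N_{ji}=-S(q_i^0,p_j^0)$. Minimality of $r$ gives $N(e)=0$. At $z=e$, set
$$s_j(p)=g(p)S(p,p^0_j),\qquad s_i^*(q)=S(q^0_i,q)/g(q).$$
The apparent poles cancel, because $N(e)=0$ and $\Theta$ is $\mathcal L$-periodic. The matrices $(s_j(p^0_i))$ and $(s^*_j(q^0_i))$ are diagonal and invertible, which proves independence.

Apply (1) at $z_0$ to $(p,q_i^0)$ and $(q,p_j^0)$, with $z=e$, and let $q\to p$. This gives $M\dot a_p=s(p)s^*(p)^T$. Now multiply the first row of $N$, and $s_1$, by $(-1)^rc$. The cases $k=0$, $k=r$ and $k=1$ of (8) give the remaining formulas in (6) and (7).

The image of $M$ contains the invertible matrix $\sum_{i=1}^rs(p_i)s^*(p_i)^T$ for generic $\mathbf p$. So $r$ is the multiplicity of $e$. The same $\mathbf p^0,\mathbf q^0$ serve at nearby points of $\Theta_r$, which proves the assertions about that set. ∎

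We record three consequences.

**(A)** For $z\in\Theta$, the function $F_1(z;p,q)$ is a holomorphic function of $p$ times a holomorphic function of $q$. If $e$ has multiplicity $r$, then $e+a_p-a_q$ has multiplicity at least $r-1$, with equality for generic $p,q$.

**(B)** At a double point, the quadratic Taylor term of $\theta$ is $Q_e(v)=\det Mv$. No matrix of rank one is orthogonal to the image of $M$ for the form $\det$, because $[s,\alpha][s^*,\beta]\not\equiv0$ for nonzero $\alpha,\beta$. Every plane of $2\times2$ matrices contains a matrix of rank one. So the orthogonal complement is zero or is spanned by an invertible matrix. Thus $\ker M$ is the radical of $Q_e$, and $M$ has rank $4$ or $3$. We call this the *rank of $e$*. In rank three there is an invertible matrix $K$ such that $[\alpha,K\beta]=0$ whenever $\alpha\beta^T$ is in the image of $M$.

**(C)** A *base point* of a double point $e$ is a point $q$ with $s(q)=0$. In that case (6) gives $e+a_q-a_p\in\Theta_2$ for all $p$. Call the base point *proper* if $s^*(q)\ne0$.

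If $e_3$ has multiplicity three, then for generic $p,q$ the double point $e_3+a_p-a_q$ has the proper base point $q$. Indeed, if $\hat s,\hat s^*$ belong to $e_3$, then (6) gives, up to constants,
$$[s(p_1),s(p_2)]=\det\big(\hat s(p_1),\hat s(p_2),\hat s(p)\big)\prod_i\frac{E(p_i,q)}{E(p_i,p)},$$
and the same formula for $s^*,\hat s^*$ with $p$ and $q$ exchanged. At $p_1=q$ the first expression vanishes identically in $p_2$, and the second does not.

**Lemma 6.** *If $w+a_p\in\Theta$ for all $p$, then the functionals $d\theta_{w+a_p}$ span a space of dimension at most two.*

**Proof.** Suppose $d\theta_z\ne0$ at $z=w+a_{q_1}$. Choose generic $p_2,q_2$, so that $F_1(z;p_2,q_2)\neq0$. Differentiate (1), for $k=2$, with respect to $z$. The result expresses $d\theta_{w+a_{p_1}}$, for generic $p_1$, as a combination of $d\theta_{w+a_{q_1}}$ and $d\theta_{w+a_{p_2}}$. ∎

Define
$$\mathcal N=\{v\in V_0:\ \partial_v\theta/\theta\text{ is an affine function}\}.$$
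This is a closed subspace, and $\Theta+\mathcal N=\Theta$.

**Lemma 7.** *Let $\psi$ be a holomorphic map from a subdisc of $\mathbb D$ into $\mathbb D$. If $a_{\psi(x)}-a_x$ is constant modulo $\mathcal N$, then $\psi(x)$ and $x$ have the same image in $C$.*

**Proof.** Let $e$ be a double point. The zero set of
$$(p,q)\mapsto\theta(e+a_{\psi(x)}-a_x+a_p-a_q)$$
does not depend on $x$, and it contains $\{p=x\}$ by (A). So the function vanishes identically. By (6), this is impossible for generic $x$ unless $E(\psi(x),x)\equiv0$. Here $\psi$ is nonconstant, since otherwise $\mathcal N=V_0$ and $\theta$ would have no zeros. ∎

## 4. The correspondence between two Fay curves

Let $(C_1,a,E_1)$ and $(C_2,b,E_2)$ be Fay curves for the same $\theta$ and $\mathcal L$. Write $s,s^*$ and $t,t^*$ for their respective maps from Lemma 5.

**Lemma 8.** *There is a connected submanifold $\Sigma\subset V_0$ of codimension $d\le4$, open in $\Theta_2$ and consisting of double points, of one of the following types.*

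- *Type 4: every point of $\Sigma$ has rank four.*
- *Type 3: every point of $\Sigma$ has a base point on $C_2$, and every double point joined to $\Sigma$ by a path of double points has rank three.*

*Moreover, $\Theta_3$ contains no submanifold of codimension $d+1$.*

**Proof.** Near a double point, $\Theta_2$ is given by the four equations $N=0$, at least three of which have independent differentials. So $\Theta_2$ is locally the zero set of one function on a connected submanifold of codimension three. The identical vanishing of this function is an open and closed condition on the double point, and it forces rank three. A nonzero holomorphic function has a smooth zero set near any zero of locally minimal multiplicity. So manifold points are dense among the double points.

Suppose $e$ has a proper base point $q$ on $C_2$, and all nearby double points have rank three. By (B), $t=\rho Kt^*$ near $q$, with a holomorphic function $\rho$ depending continuously on the double point. By Hurwitz's theorem, all nearby double points have base points.

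Choose $\Sigma$ by the first applicable rule.

1. If $\Theta_2$ has codimension three at some double point with a proper base point on $C_2$, choose $\Sigma$ there.
2. If a point of rank four exists, choose $\Sigma$ there.
3. Otherwise, choose $\Sigma$ near a double point with a proper base point on $C_2$. Such a point exists by (A) and (C).

Rule 2 gives type 4, and the other rules give type 3.

Suppose $\Theta_3$ contains a submanifold of codimension $d+1$. By (A), after shrinking and translating it, we may assume that its points $e_3$ have multiplicity exactly three. The $\dot b_p$ span a dense subspace. Hence the points $e_3+b_p-b_q$, with $(p,q)$ near a generic pair, form a submanifold of double points of codimension $d-1$. Therefore $d=4$. But by (C) the first rule then applies, giving $d=3$. This is a contradiction. ∎

Call a double point **aligned** if the two curves can be given the same $M$:
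$$M\dot a_x=s(x)s^*(x)^T,\qquad M\dot b_y=t(y)t^*(y)^T.$$
Here we allow the changes $(M,t,t^*)\mapsto(PMP'^T,Pt,P't^*)$ with $\det P\det P'=1$, which preserve (6) and (7).

By (B) and Witt's theorem, the two maps $M$ always differ by an isometry of the quadratic space of $2\times2$ matrices. The changes just described form the identity component of its isometry group. Transposition lies in the other component.

In rank three the isometry can be chosen in either component, so the point is aligned. In rank four its component is locally constant on $\Theta_2$. Replacing $b$ by $-b$ replaces $(M,t,t^*)$ by $(M^T,-t^*,t)$. **After this replacement, if necessary, every point of $\Sigma$ is aligned.**

**Lemma 9.** *At an aligned double point $e$ there is a holomorphic function $D$ on $\mathbb D^2$, whose divisor has no horizontal or vertical components, such that*
$$\frac{\theta(e+a_x-a_{x'}+b_y-b_{y'})}{E_1(x,x')E_2(y,y')}
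=[s(x),t(y)]\,[s^*(x'),t^*(y')]\,\frac{D(x,y')D(x',y)}{D(x,y)D(x',y')}.\tag{9}$$
*The divisor of $D$ is reduced and descends to a closed analytic curve $\Gamma_e\subset C_1\times C_2$. On it, $[s(x),t(y)]=[s^*(x),t^*(y)]=0$.*

**Proof.** Divide the left side by the two brackets, and call the resulting meromorphic function $R(x,x';y,y')$. By (A), for fixed $y,y'$ it is a function of $x$ times a function of $x'$. The same holds with the curves exchanged. By (7), $R=1$ when $x=x'$ and when $y=y'$. So $R$ is a multiplicative cocycle in each pair of variables, and (9) holds with $D(x,y)=R(x,x_0;y_0,y)$ for generic $x_0,y_0$.

Up to factors depending on one variable, this $D$ equals
$$\theta(z_0+a_x-b_y),\qquad z_0=e-a_{x_0}+b_{y_0}.\tag{10}$$
Such factors do not affect (9). We may therefore take $D$ holomorphic, with the divisor of (10) minus its horizontal and vertical components. This divisor is invariant under both deck groups.

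The left side of (9) is holomorphic, so $D$ divides both $[s(x),t(y)]$ and $[s^*(x),t^*(y)]$. The ratio $s_2/s_1$ is nonconstant, so the first bracket vanishes simply at a generic point of each component of $\Gamma_e$. ∎

**Lemma 10.** *Let $\gamma,\gamma'$ be loops in $C_1$, and let $\delta$ be a loop in $C_2$ with $\int_\delta db=\int_{\gamma'}da$. If $\Delta$ is the diagonal of $C_1\times C_1$, then*
$$\Gamma_e\cdot(\gamma\times\delta)=\Delta\cdot(\gamma\times\gamma').$$
*In particular, $\Gamma_e$ is nonempty if $C_1$ has positive genus.*

**Proof.** Let $z_1$ be a simple zero of $\theta$. By (6), the divisor of $\theta(z_1+a_x-a_{x'})$ is $\Delta$ plus horizontal and vertical components. This function and (10) define sections of line bundles on the tori $\gamma\times\gamma'$ and $\gamma\times\delta$. Horizontal and vertical components can be avoided by moving the loops. So the degrees of the bundles are the two intersection numbers.

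The corresponding maps $\mathbb R^2\to V_0$ have the same periods. They are therefore equivariantly homotopic, by linear interpolation, and the degrees agree. ∎

## 5. The correspondence is a conformal map

A *branch* of $\Gamma_e$ is an injective holomorphic function $\varphi$ on a subdisc of $\mathbb D$ with $D(x,\varphi(x))=0$. For a branch, put
$$w_x=a_x-b_{\varphi(x)}.$$
Our aim is to prove that $\dot w_x\in\mathcal N$.

**Lemma 11.** *Let $e\in\Sigma$ and let $\varphi$ be a branch of $\Gamma_e$. For $x'$ near $x$, the point $\tilde e=e+w_x-w_{x'}$ belongs to $\Sigma$, and $Q_{\tilde e}$ is proportional to $Q_e$.*

**Proof.** The conditions $\tilde e\in\Theta_2$ and $Q_{\tilde e}\in\mathbb CQ_e$ are analytic in $(x,x')$. So it suffices to treat generic $x$, and generic $x'$ near $x$.

Say that two aligned double points have *the same pencils* if they have the same functions
$$\partial_p\partial_y\log[s(p),t(y)],\qquad \partial_p\partial_y\log[s^*(p),t^*(y)].$$
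These functions determine cross-ratios. So the condition means that one constant matrix $P$ carries $s,t$ to scalar-function multiples of $\tilde s,\tilde t$, and one constant matrix $P'$ does the same for $s^*,t^*$. In rank three the two functions coincide, by (B).

It suffices to show that $\tilde e\in\Sigma$ has the same pencils as $e$. Indeed, write $\tilde s=\rho Ps$ and $\tilde s^*=\rho^*P's^*$. Compute $d\theta(\dot a_p)$ by (7) in two ways at the point
$$e+a_x-a_{x'}=\tilde e+b_{\varphi(x)}-b_{\varphi(x')}.$$
Since $t(\varphi(x))\parallel s(x)$ and $t^*(\varphi(x'))\parallel s^*(x')$, the comparison shows that $\rho(p)\rho^*(p)$ is constant. By density $\tilde M$ is a multiple of $PMP'^T$, so the quadratic forms are proportional.

**Type 4.** Fix $x$. By (9), $e+w_x+b_y-a_p\in\Theta$ for all $y,p$. Let $G(y,p)$ be the differential of $\theta$ at this point. By Lemma 6, the values of $G$ span at most two dimensions when either variable is fixed.

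Choose bases in which $s(x)$ and $s^*(x)$ are multiples of the first basis vector. Let $l_{ij}$ be the values of $l$ on pairs of basis vectors. These four functionals are independent. Write $t(y)\parallel(1,\xi)$ and $s^*(p)\parallel(1,\eta)$, and use $\xi,\eta$ as local coordinates at generic $y,p$. By (7),
$$G(\varphi(x),p)\parallel l_{11}+\eta l_{12},\qquad G(y,x)\parallel l_{11}+\xi l_{21}.$$

The vector $v_0=\dot b_{\varphi(x)}$ is annihilated by $l_{11},l_{12},l_{21}$. Differentiating (9) in $y'$ shows that $G(y,p)(v_0)$ equals $D(p,y)$ times nonzero meromorphic functions of one variable. Hence $G^\circ=G/G(v_0)$ satisfies
$$\partial_\xi G^\circ=\alpha\,(l_{11}+\eta l_{12}),\qquad \partial_\eta G^\circ=\beta\,(l_{11}+\xi l_{21})$$
for scalar functions $\alpha,\beta$. Equality of mixed derivatives gives
$$\partial_\eta(\eta\alpha)=0,\qquad\partial_\xi(\xi\beta)=0,\qquad\partial_\eta\alpha=\partial_\xi\beta.$$
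Thus $\alpha=-\kappa/(\xi^2\eta)$ and $\beta=-\kappa/(\xi\eta^2)$ for a constant $\kappa$. Integrating,
$$G^\circ=\frac{\kappa}{\xi\eta}\,l\big((1,\xi),(1,\eta)\big)+\ell$$
for a constant functional $\ell$. Both $G^\circ$ and the first term on the right annihilate $\dot b_y$. These vectors have dense span, so $\ell=0$. Therefore
$$G(y,p)=\lambda(y,p)\,l(t(y),s^*(p)),\tag{11}$$
where, by evaluation on $v_0$, $\lambda$ is $D(p,y)$ times functions of one variable.

In particular $G(\varphi(x'),x')=0$, which says that $\tilde e\in\Theta_2$. Since $\tilde e$ is near $e$, it lies in $\Sigma$. Moreover,
$$G(y,x')=d\theta_{\tilde e+b_y-b_{\varphi(x')}},\qquad G(\varphi(x'),p)=d\theta_{\tilde e+a_{x'}-a_p}.$$
Evaluate the first identity on $\dot a_p$ and the second on $\dot b_y$, using (11) and (7) at $\tilde e$. Applying $\partial_p\partial_y\log$ shows that the pencils agree.

**Type 3.** We first prove a transport statement.

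*Suppose $e_q=u-b_q\in\Theta_2$ for all $q$, and the double points in this family have rank three. Then they have the same pencils, and the same $D$ can be used for all of them. At a double point $e_q$, we have $s(p)=0$ whenever $D(p,q)=0$.*

Let $e_q$ be a double point and let $q'$ be generic. The function
$$\theta(u-b_q-b_{q'}+a_p-a_{p'}+b_y)$$
is given by (9) both at $e_q$ and at $e_{q'}$. Applying $\partial_{p'}\partial_y\log$ shows that the two functions $D$ agree up to factors of one variable. We take them equal. Applying $\partial_p\partial_y\log$ then shows that the pencils agree. Finally, comparing the dependence on $p$ gives
$$s_q(p)D(p,q')=P\,s_{q'}(p)D(p,q)$$
for a constant matrix $P$. Given $p$, choose $q'$ with $D(p,q')\ne0$. This proves the statement. It also holds with the two curves exchanged.

Now let $q_0$ be a base point of $e$ on $C_2$, and move base points three times:
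$$e_1=e+b_{q_0}-b_{\varphi(x)},\qquad e_2=e_1+a_x-a_{x'},\qquad \tilde e=e_2+b_{\varphi(x')}-b_{q_0}.$$
By (C), $e_1$ is a double point for generic $x$. By transport it has the base point $x$ on $C_1$. Hence $e_2$ is a double point for $x'$ near $x$, and by transport it has the base point $\varphi(x')$ on $C_2$. Hence $\tilde e\in\Theta_2$, and so $\tilde e\in\Sigma$.

In each of these three families, the double points correspond to the complement of a discrete subset of $\mathbb D$. They are therefore joined to $\Sigma$ and have rank three, as transport requires. Each move preserves the pencils. ∎

**Lemma 12.** *For every $e_0\in\Sigma$ and every branch of $\Gamma_{e_0}$, we have $\dot w_x\in\mathcal N$.*

**Proof.** Since $\mathcal N$ is closed, we may work near a generic point of the branch. We shrink $\Sigma$ around $e_0$ as needed.

*The branch does not depend on $e$.* For fixed generic $p,y$, the function $y'\mapsto\theta(e_0+a_x-a_p+b_y-b_{y'})$ has a simple zero at $\varphi(x)$. The implicit function theorem continues this zero to a branch $\varphi_e$ of $\Gamma_e$, holomorphic in $e\in\Sigma$. Put
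$$z=e+a_x-a_p+b_y-b_{\varphi_e(x)}\in\Theta.$$
If $p$ is near $x$, then $z=\tilde e+b_y-b_{\varphi_e(p)}$ with $\tilde e$ as in Lemma 11. By (7) and (B), $d\theta_z$ annihilates $\ker M_{\tilde e}=\ker M_e$, which contains $T_e\Sigma$. By analytic continuation this holds for all $p$. Differentiating $\theta(z)=0$ along $\Sigma$ now shows that $\varphi_e(x)$ is independent of $e$.

*The manifold $\Sigma$ extends along lines.* Fix $x$ and put $v=\dot w_x$. We may assume $v\neq0$. By Lemma 11 and the previous paragraph, the constant vector $v$ is tangent to $\Sigma$ everywhere, and the line $\mathbb CQ_e$ is constant in the direction $v$. By analytic continuation,
$$e+\zeta v\in\Theta_2,\qquad Q_{e+\zeta v}=k(e,\zeta)\,Q_e\qquad(e\in\Sigma,\ \zeta\in\mathbb C),\tag{12}$$
with $k$ holomorphic and $k(e,0)=1$. Restrict $e$ to a hyperplane section of $\Sigma$ transverse to $v$. The points $e+\zeta v$ then form a submanifold of codimension $d$. If $k$ had a zero, $\Theta_3$ would contain a submanifold of codimension $d+1$, contrary to Lemma 8. So $k$ has no zeros.

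*The set $\Theta$ is invariant under $v$.* Consider the points
$$z=e+a_{\mathbf p}-a_{\mathbf q},\qquad e\in\Sigma,\quad \mathbf p,\mathbf q\in\mathbb D^2.$$
Since $d\le4$, four generic vectors $\dot a_p$ span $V_0/T_e\Sigma$. So the generic points of this form contain an open set $O$. We have
$$d^2\theta_e(\dot a_{p_1},\dot a_{p_2})=[s(p_1),s(p_2)]\,[s^*(p_1),s^*(p_2)].$$
If this is nonzero at $e$, it is nonzero at every $e+\zeta v$, by (12). The same holds for $q_1,q_2$. Formula (6) therefore shows that $\theta$ has no zeros on $O+\mathbb Cv$.

On the complement of $\Theta$, let $\varrho(z)$ be the distance from $0$ to the zeros of $\zeta\mapsto\theta(z+\zeta v)$. By Hartogs' theorem, $-\log\varrho$ is subharmonic, or identically $-\infty$, on each complex line with the zeros of $\theta$ removed. It equals $-\infty$ on $O$, and hence everywhere. So $\Theta+\mathbb Cv=\Theta$. Consequently $h=\partial_v\theta/\theta$ has no poles and is entire.

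*The function $h$ is affine.* By (12) and Witt's theorem, as in §4, replacing $e$ by $e+\zeta v$ for small $\zeta$ changes $s,s^*$ only by constant matrices and scalar functions. By (6), $h(e+a_{\mathbf p}-a_{\mathbf q})$ is therefore a sum of four functions of one variable each.

Applying $\partial_{p_1}\partial_{p_2}$ at $\mathbf p=\mathbf q$ gives $d^2h_e=0$ for all $e\in\Sigma$. So there is an affine function $h_0$ such that $h-h_0$ and its differential vanish on $\Sigma$. Each first derivative of $(h-h_0)(e+a_{\mathbf p}-a_{\mathbf q})$ depends on only one variable and vanishes when $\mathbf p=\mathbf q$. It therefore vanishes identically. Hence $h=h_0$ on $O$, and so everywhere. ∎

**Proposition 13.** *Suppose $\Theta_3\neq\varnothing$ and $C_1$ has positive genus. After possibly replacing $b$ by $-b$, the two Fay curves embed in a Riemann surface $Z=C_1\cup C_2$ such that:*

*(i) $da-db$ takes values in $\mathcal N$ on $C_1\cap C_2$;*

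*(ii) $\gamma\cdot_Z\delta=\gamma\cdot\gamma'$ for loops as in Lemma 10.*

**Proof.** Fix $e\in\Sigma$. Both projections are nonconstant on each component of the normalization of $\Gamma_e$. Suppose the projection to $C_1$ is not injective. Then over some disc there are branches $\varphi_1,\varphi_2$ with different images in $C_2$. By Lemma 12, $\psi=\varphi_2\circ\varphi_1^{-1}$ contradicts Lemma 7. The other projection is injective for the same reason.

So $\Gamma_e$ is the graph of a biholomorphism between open subsets of $C_1$ and $C_2$. Glue the surfaces along it. The result is Hausdorff because the graph is closed, and connected because the graph is nonempty. Part (i) is Lemma 12. Since $\Gamma_e$ is the part of the diagonal of $Z\times Z$ lying in $C_1\times C_2$, part (ii) is Lemma 10. ∎

## 6. Proofs of the theorems

**Proof of Theorem 1.** Identify the period lattices by $\Phi$, and apply Propositions 4 and 13. The period of $db$ along $\delta$ is $\pm\lambda_{\Phi^{-1}\delta}$, according to whether $b$ was replaced by $-b$. So (ii) is the asserted identity. ∎

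**Proof of Theorem 2.** The intersection form determines the genus. In finite genus, a maximal surface is closed and a parabolic surface is a closed surface minus a closed polar set. The classical Torelli theorem then applies. In infinite genus, take $Z$ from Theorem 1.

If $X,Y$ are maximal, then $X=Z=Y$. The intersection identity says that this identification induces $\pm\Phi$ modulo the radical.

A subdomain with nonpolar complement has a Green function. So if $X,Y$ are parabolic, then $X\setminus Y$ and $Y\setminus X$ are closed polar subsets of $X$ and $Y$. Removing them does not change the period lattices. Finally, the radical is zero in this case: a class $\gamma$ in the radical has $\sigma_\gamma$ exact, and a parabolic surface carries no nonconstant harmonic function of finite Dirichlet integral. ∎

**Proof of Theorem 3.** Apply Propositions 4 and 13 to the doubles $C_1,C_2$ of $\Omega,\Omega'$.

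First, $\mathcal N=0$. If $v\in\mathcal N$, the affine function $\partial_v\theta/\theta$ is periodic under the $c_j$, whose span is dense. It is therefore constant. By (2), $\langle v,\delta\rangle=0$ for all $\delta\in\Lambda$, so $v=0$. Thus the Abel forms of the two doubles agree, up to sign, on $C_1\cap C_2$.

Choose open halves $\Omega_1\subset C_1$ and $\Omega_2\subset C_2$ that meet in $Z$. They are copies of $\Omega,\Omega'$ or of their mirror images. On their intersection, $du_j=\pm du_j'$, with a sign independent of $j$. We claim that $\Omega_1=\Omega_2$.

Suppose $\Omega_2\not\subset\Omega_1$. Take a disc $U\subset\Omega_2$ centred at a boundary point of $\Omega_1$, and a component $O$ of $U\cap\Omega_1$. Each $u_j|_O$ extends to a nonconstant harmonic function $h_j=\pm u_j'+\text{const}$ on $U$.

Every boundary point of $\Omega$ is regular for the Dirichlet problem. So $u_j(1-u_j)\to0$ along every sequence leaving all compact subsets of $\Omega$. Hence $h_j\in\{0,1\}$ on the nonempty set $U\cap\partial O$, while $0<h_j<1$ on $O$. By the maximum principle, $O$ is not dense in $U$. Thus $U\cap\partial O$ separates $U$ and is uncountable.

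This set lies in two level curves of $h_1$. So it has uncountably many points on some regular analytic arc. By analyticity, every $h_j$ is constant on that arc. Reflection in the arc therefore changes the sign of every $du_j'$. So does the anticonformal involution of $C_2$, acting on their odd extensions. The composition of these two maps is a local conformal map that preserves $db$ and sends points of $\Omega_2$ to the other half of $C_2$. This contradicts Lemma 7.

Hence $\Omega_2\subset\Omega_1$, and by symmetry they are equal. We obtain a conformal or anticonformal homeomorphism $f:\Omega\to\Omega'$ with $u_j'\circ f=\pm u_j+\text{const}$. Every harmonic measure here has range $(0,1)$. So either $u_j'\circ f=u_j$ for all $j$, or $u_j'\circ f=1-u_j$ for all $j$. The second alternative contradicts $u_1+u_2+u_3\le1$ and $u_1'+u_2'+u_3'\le1$. ∎
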